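\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{The critical dimension in the $\sigma_k$-Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\sigma_k$-Yamabe problem, fully nonlinear equation, critical dimension}
\subjclass[2020]{Primary 53C21; Secondary 35J60, 58J05}

\begin{abstract}
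We locate the dimension in which the $\s_k$-Yamabe problem ceases to be solvable. Fix an integer $N$, let $k$ be large, and put $n=2k+N$. We prove that every admissible conformal class on every closed $n$-manifold contains a metric of constant $\s_k$-curvature if and only if $N\le7$. For $N\ge8$ the counterexamples are smooth metrics on the sphere, arbitrarily close to the round metric in $C^4$. Thus the critical dimension is $2k+8$ for all large $k$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$, with Schouten tensor
\[
A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big).
\]
Write $\s_k(g)$ for the $k$-th elementary symmetric function of the eigenvalues of $g^{-1}A_g$. The metric is \emph{admissible} if these eigenvalues lie in the cone $\Gamma_k=\{\s_1>0,\dots,\s_k>0\}$. The $\s_k$-Yamabe problem goes back to Viaclovsky \cite{V} and Chang--Gursky--Yang \cite{CGY}. It asks whether every admissible metric is conformal to an admissible metric $\hat g$ with
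\begin{equation}\label{eq}
\s_k(\hat g)=2^{-k}\tbinom nk ,
\end{equation}
which is the value on the unit sphere.

For $k=1$ this is the positive case of the Yamabe problem; see \cite{LP}. The answer is also affirmative in the following cases:
\begin{itemize}
\item $k=2$, by Chang--Gursky--Yang \cite{CGY}, Ge--Wang \cite{GeW} and Sheng--Trudinger--Wang \cite{STW};
\item $g$ locally conformally flat, by Guan--Wang \cite{GW1} and Li--Li \cite{LL1,LL2};
\item $n\le2k$, by Gursky--Viaclovsky \cite{GV}, Trudinger--Wang \cite{TW} and Li--Nguyen \cite{LN}.
\end{itemize}
In the first two cases the equation is variational. Ge--Wang--Wei \cite{GWW} recently showed that it can then be solved by minimizing over the larger cone $\Gamma_{k-1}$. For $k\ge3$ there is in general no variational structure \cite{BG}, and these works leave open the range $3\le k<n/2$; see \cite[Problem 1.1]{LN}.

Our main result determines, for large $k$, how far beyond $n=2k$ solvability persists.

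\begin{thm}\label{main}
For every integer $N$ there is $k_0(N)$ with the following property. If $k\ge k_0(N)$ and $n=2k+N$, then the $\s_k$-Yamabe problem is solvable on every closed admissible $n$-manifold if and only if $N\le7$.

In particular, for all large $k$ the smallest dimension in which the problem can fail is $2k+8$.
\end{thm}

In view of the results for $n\le2k$, this is the combination of the next two theorems. Most of the paper is devoted to the first.

\begin{thm}\label{neg}
Let $N\ge8$, let $k$ be sufficiently large, and put $n=2k+N$. There are $C^\infty$ metrics $g$ on $\Sn$, arbitrarily close to the round metric in $C^4$, such that no metric conformal to $g$ has constant $\s_k$-curvature.
\end{thm}

\begin{thm}\label{pos}
Let $1\le N\le7$, let $k$ be sufficiently large, and put $n=2k+N$. Then \eqref{eq} has an admissible solution in every admissible conformal class on a closed $n$-manifold.
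\end{thm}

The metrics in Theorem \ref{neg} have $A_g>0$, so they are admissible. We do not estimate $k_0(N)$, and we make no claim for small $k$ or for $n$ much larger than $2k$.

The closest earlier results concern compactness. For $k=1$ the set of solutions can be noncompact when $n\ge25$, by Brendle \cite{B} and Brendle--Marques \cite{BM}; for lower dimensions see Khuri--Marques--Schoen \cite{KMS}. For $k=2$ it can be noncompact when $n\ge27$, by Deng--Lu--Wei \cite{DLW}. In those problems a minimizer always exists. From \cite{AM,B,BM} we take the reduced energy on the space of round metrics, and the idea of giving it critical points at small scales by multiplying a quadratic tensor of Weyl type by a polynomial. From Asimov \cite{As} we take round handles, which he used to construct flows without rest points.

\medskip
\noindent{\it Organization of the paper.}
Section 2 explains the strategy and lists the results we quote. In Section 3 we derive a balancing condition at leading order. The examples are constructed in Section 4, and a finer balancing condition for them is established in Section 5. Theorem \ref{neg} is proved in Section 6. Theorem \ref{pos} is proved in Section 7, which depends only on Sections 2 and 3.

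\section{The idea of proof}

\subsection{Three forces}
The following picture is only a guide. Near its highest point, a solution is close to a round metric with some center $\xi$ and scale $\lambda$. The Kazdan--Warner identities say that the total force on $p=(\xi,\lambda)$ vanishes. This force has three parts.
\begin{itemize}
\item The gradient of an energy $\Phi(p)$, quadratic in the Weyl tensor. A Taylor term of the metric of degree $d$ contributes $\lambda^{2d}$.
\item A mass term of order $\lambda^N$, which pushes towards larger $\lambda$.
\item A small \emph{drift}, which is not a gradient and is present only for $k\ge3$.
\end{itemize}
The degrees $2$ and $3$ do not interact, by parity, and they push in the same direction as the mass. This gives Theorem \ref{pos}.

When $N\ge8$, the degree $4$ is no longer dominated by the mass, and $\Phi$ can have a ridge running down to $\lambda=0$. We arrange that the critical set of $\Phi$ is an infinite sequence of circles on such a ridge, and that the drift along each circle is nonzero. On the first circles the drift comes from a local cubic term. On the others it comes from the distant part of the sphere, where the equation degenerates. We also keep $\Phi\ll\lambda^N$ on the ridge, which excludes solutions with several bubbles.

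\subsection{Notation and known results}
Throughout, $N\ge1$ is fixed, $k$ is large, $n=2k+N$, and
\[
\tau=N/k,\qquad\text{so that }2+\tau=n/k .
\]
The Schouten tensor of $e^{-2w}g$ is
\[
\mathcal S_g[w]=A_g+\n^2w+dw\otimes dw-\tfrac12|dw|^2g .
\]
We denote by $T_j$ the Newton tensors, so that $\tr T_j=(n-j)\s_j$. A superscript $\circ$ denotes the trace-free part, and $*$ denotes a contraction. When we work with sequences, we omit the index and pass to subsequences freely.

For a radial function $b(\rho)$ on $\R^n$ put $m_b=\rho^{1+\tau}b'$. With $\nu=\n\rho$,
\begin{equation}\label{radial}
\n^2b=m_b\,\rho^{-2-\tau}\big(I-\tfrac nk\nu\otimes\nu\big)+m_b'\,\rho^{-1-\tau}\nu\otimes\nu .
\end{equation}
The matrix $I-\frac nk\nu\otimes\nu$ lies on $\p\Gamma_k$. At this matrix $T_{k-1}$ is a positive multiple of
\[
\Xi=\nu\otimes\nu+\tfrac{1+\tau}{n-1}(I-\nu\otimes\nu)>0 ,
\]
so $\la\Xi,\cdot\ra\ge0$ on $\overline\Gamma_k$. Hence $\n^2b\in\overline\Gamma_k$ implies $m_b'\ge0$. If $0<\rho|m_b'|\le Cm_b$, then $\n^2b$ has distance at least $c|m_b'|\rho^{-1-\tau}$ from $\p\Gamma_k$. It lies inside or outside the cone according to the sign of $m_b'$. We call the distance from $\p\Gamma_k$ the \emph{margin}.

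We use the following results.
\begin{itemize}
\item[(R1)] \cite{GW2,Ch} Let $g$ be a metric on $B_1$, bounded in $C^4$ and uniformly positive. If $\mathcal S_g[w]\in\Gamma_k$ and $\s_k^{1/k}(\mathcal S_g[w])=c\,e^{-2(1-\e)w}$ with $0\le\e\le\frac12$, then $|\n w|^2+|\n^2w|\le C(1+c\,e^{-2(1-\e)\inf w})$ on $B_{1/2}$.
\item[(R2)] \cite{LL2} An admissible solution of \eqref{eq} conformal to the Euclidean metric of $\R^n$ is one of the round metrics $g_p$ below.
\item[(R3)] \cite{Sa}, \cite[Theorem 1.2]{LZ} Let $V$ be a smooth solution of a degenerate elliptic equation that is smooth and strictly elliptic near the $2$-jets of $V$. A viscosity solution that is uniformly close to $V$, of an equation whose coefficients are close in $C^1$, is locally close to $V$ in $C^{2,\alpha}$. For us strict ellipticity means $T_{k-1}>0$.
\item[(R4)] \cite[Section 5]{LN} If $g$ is admissible and $\e>0$ is small, the subcritical equation $\s_k^{1/k}(\mathcal S_g[w])=e^{-2(1-\e)w}$ has an admissible solution on $M$. Indeed, its solutions are bounded by the Liouville theorem of \cite{LL2}, and their degree is nonzero.
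\item[(R5)] \cite{As} A compact connected $4$-dimensional cobordism with vanishing relative Euler characteristic can be built from round handles $S^1\times D^i\times D^{3-i}$. It therefore carries a function, constant on each end, whose critical set consists of circles near which it equals $\mathrm{const}+|x_+|^2-|x_-|^2$.
\end{itemize}

\section{The balancing condition}

\subsection{The reduced energy}
Identify $\Sn=\R^n\cup\{\infty\}$. For $p=(\xi,\lambda)$ in the upper half-space put
\[
g_p=U_p^2|dx|^2,\qquad U_p=\frac{2\lambda}{\lambda^2+|x-\xi|^2}.
\]
We regard a symmetric $2$-tensor $h$ as a field of endomorphisms, so that it makes sense for all $g_p$ at once. Let $W(h)$ be its linearized Weyl tensor, and let $h^{TT}$ be its transverse traceless part with respect to $g_p$. With $\mathsf L=\n^*\n+2$, the linearization of $A_g-\frac12g$ in the direction $h^{TT}$ is
\[
E_p(h)=\frac{\mathsf Lh^{TT}}{2(n-2)} .
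\]
Define the symmetric bilinear form
\[
Q_p(h,h')=\int_{\Sn}\Big(\la W(h),W(h')\ra+\frac{(n-2)(n-3)(n-4)}{k-1}\la E_p(h),h'\ra\Big)dv_{g_p}.
\]
Let $C_{ijl}=\n_iA_{jl}-\n_jA_{il}$ be the Cotton tensor, so that $\n^aW_{ijal}=(n-3)C_{ijl}$. Integration by parts gives
\[
\int|W(h)|^2=\frac{n-3}{n-2}\int\la\mathsf L(\mathsf L+n-2)h^{TT},h^{TT}\ra .
\]
Hence, for $k\ge N$,
\begin{equation}\label{QW}
\int|W(h)|^2\le Q_p(h,h)\le3\int|W(h)|^2 .
\end{equation}
The \emph{reduced energy} is $\Phi(p)=Q_p(h,h)$. A conformal vector field $X$ acts on $p$, and by naturality
\begin{equation}\label{dPhi}
X\Phi(p)=2Q_p(h,L_Xh).
\end{equation}

The next lemma underlies our Kazdan--Warner identities; compare \cite{Han}.

\begin{lem}\label{div}
For any metric $g$ put $\hat E=A_g-\frac12g$. Then $\dv T_1(\hat E)=0$ and $\dv T_j(\hat E)=C*\hat E^{\,j-1}$. For any vector field $X$,
\[
\la X,\dv T_2(\hat E)\ra=-\frac{\la W,L_XW\ra}{4(n-3)(n-4)}+\dv\big(X*W*(W+\hat E)\big)+W*(W+\hat E)*(L_Xg)^\circ ,
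\]
where $L_X$ acts on the Weyl tensor of type $(3,1)$.
\end{lem}

\begin{proof}
The first two formulas follow from the Bianchi identity and the expression of $T_j$ by Kronecker symbols. In particular $(\dv T_2(\hat E))_i=-C_{ijl}A^{jl}$. Put $(W\cdot C)_i=W_{ijab}C^{abj}$ and $(W^2)_{ij}=W_{iabc}W_j{}^{abc}$. The second Bianchi identity gives
\[
\dv\big(W^2-\tfrac14|W|^2g\big)=(n-4)\,W\cdot C .
\]
Modulo the two kinds of error terms in the statement, we obtain
\[
(n-3)X^iC_{ijl}A^{jl}\equiv-\tfrac12\la X,W\cdot C\ra\equiv-\frac{|W|^2\dv X}{8n}\equiv\frac{\la W,L_XW\ra}{4(n-4)} .
\]
The last step uses $\dv(|W|^2X)=2\la W,L_XW\ra+\frac{n-4}n|W|^2\dv X+W*W*(L_Xg)^\circ$.
\end{proof}

\subsection{The highest bubble}\label{highest}
Consider a sequence of points $p$ with $\xi$ and $\lambda$ bounded, and of metrics $g'=g_p(1+h)$ on $\Sn$. Put $\varrho=\lambda+\dist_{g_p}(\cdot,\infty)$. Assume that, with respect to $g_p$,
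\begin{equation}\label{H}
|\n^jh|\le C\kappa\lambda^2\varrho^{-2-j}\quad(j\le4),\qquad\|h\|_{W^{4,16}}\le Ca,\qquad\kappa,a\to0 .
\end{equation}
Let $\hat g=u^{4/(n-2)}g'$ be admissible solutions of \eqref{eq} such that
\begin{equation}\label{top}
u\le C\varrho^{2-n},\qquad u\to1\ \text{ in }C^2(\{\varrho\ge c\})\text{ for every }c>0 .
\end{equation}
By (R1), (R2) and the Evans--Krylov theorem, \eqref{top} is what one obtains by rescaling a sequence of solutions at the maximum of the conformal factor.

Put $\varphi=u-1$, $\mathcal V=\frac{n-2}2(\s_1(g')-\frac n2)$ and $\mathcal L=-\Delta_{g'}-n+\mathcal V$. The equation for the scalar curvature reads $\mathcal L\varphi=-\mathcal V+\mu$, where
\begin{equation}\label{mu}
\mu=\tfrac{n-2}2\big(\s_1(\hat g)-\tfrac n2\big)u^{\frac{n+2}{n-2}}+\tfrac{n(n-2)}4\Big(u^{\frac{n+2}{n-2}}-1-\tfrac{n+2}{n-2}\varphi\Big).
\end{equation}
By Maclaurin's inequality and convexity, $\mu\ge0$. From now on $\hat E=A_{\hat g}-\frac12\hat g$. Where $\hat E$ and $\varphi$ are small, \eqref{eq} gives
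\begin{equation}\label{expand}
\s_1(\hat E)+\tfrac{2(k-1)}{n-1}\s_2(\hat E)=O(|\hat E|^3),\qquad\mu\le C(|\hat E|^2+\varphi^2).
\end{equation}

Let $\mathcal K$ be the space of first spherical harmonics of $g_p$. Let $\chi_0\ge0$ be a fixed radial cutoff function supported in $\{|x-\xi|<\lambda\}$. After moving $p$ by a hyperbolic distance $o(1)$, we may assume that $\varphi\perp\chi_0\mathcal K$.

By \eqref{H} and Hardy's inequality, $\mathcal L$ differs from $-\Delta_{g_p}-n$ by an operator $W^{j+2,q}\to W^{j,q}$ of norm $O(\kappa)$, for $j\le2$ and $2\le q\le16$. So the problem $\mathcal L\phi\in F+\chi_0\mathcal K$, $\phi\perp\chi_0\mathcal K$, is uniformly solvable. The Newtonian potential of $|\mathcal V|$ is $O(\kappa)$, and hence the Green function of this problem satisfies the usual bounds
\begin{equation}\label{green}
c\,d(x,x')^{2-n}-C\le\mathcal G(x,x')\le C\,d(x,x')^{2-n}.
\end{equation}
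We split $\varphi=\varphi_1+\varphi_2$, with $\varphi_1=-\mathcal G\mathcal V$ and $\varphi_2=\mathcal G\mu$. Then
\begin{equation}\label{phi1}
|\n^j\varphi_1|\le C\kappa\lambda^2\varrho^{-2-j}\quad(j\le3),\qquad\|\varphi_1\|_{W^{4,16}}\le Ca .
\end{equation}

\begin{prop}\label{rough}
Let $Z_\xi=(x-\xi)\cdot\p$. Then $\int\mu\le Ca^2$ and $Q_p(h,L_{Z_\xi}h)\le o(a^2)$.
\end{prop}

\begin{proof}
Put $\mathfrak m=a^2+\int\mu$, $\tilde g=(1+\varphi_1)^{4/(n-2)}g'$ and $\tilde E=A_{\tilde g}-\frac12\tilde g$. The expression \eqref{mu} for $\tilde g$ is $\tilde\mu=\mathcal L\varphi_1+\mathcal V\in\chi_0\mathcal K$. The linearized scalar curvature of any tensor is orthogonal to $\mathcal K$, so $\tilde\mu=O(a^2)$. To first order, $\varphi_1$ therefore cancels the conformal part of $h$ up to an element of $\mathcal K$. Thus
\begin{equation}\label{Etilde}
\tilde E=E_p(h)+O(a^2)\quad\text{in }W^{1,8}.
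\end{equation}

We have $\mathcal L\varphi_2=\mu-\tilde\mu$ and $\|\varphi_2\|_{L^1}\le C\mathfrak m$. By \eqref{top}, \eqref{expand} and interior estimates, $\varphi_2=O(\mathfrak m)$ in $W^{2,8}(\{\varrho\ge c\})$. On these sets, therefore,
\[
\mu-\tilde\mu=-\tfrac{n-2}2S+o(\mathfrak m),\qquad S:=\s_1(\tilde E)+\tfrac{2(k-1)}{n-1}\s_2(\tilde E).
\]
Here $S=O(a^2)$ in $L^8(\Sn)$. Since $\mu\ge0$, there are numbers $m_\infty\ge0$ such that, weakly as measures on $\Sn$,
\begin{equation}\label{weak}
\mu-\tilde\mu=-\tfrac{n-2}2S+m_\infty\delta_\infty+o(\mathfrak m).
\end{equation}

Let $\psi=\dv_{g_p}Z_\xi\in\mathcal K$, so that $\psi(\infty)=-n$. The function $\tilde\psi=\psi-\mathcal G\mathcal L\psi$ satisfies $\mathcal L\tilde\psi\in\chi_0\mathcal K$ and $|\tilde\psi-\psi|\le C\kappa$. Hence
\[
\int\tilde\psi\,(\mu-\tilde\mu)=\int\varphi_2\,\mathcal L\tilde\psi=0 .
\]
Next integrate $\dv(T_j(\tilde E)Z_\xi)$ over $(\Sn,\tilde g)$ for $j=1,2$. Lemma \ref{div} and \eqref{Etilde} give, up to $O(a^3)$,
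\[
\frac{n-1}n\int\s_1(\tilde E)\psi=\frac12\int\la E_p(h),L_{Z_\xi}h\ra,\qquad
\frac{n-2}n\int\s_2(\tilde E)\psi=\int\frac{\la W(h),W(L_{Z_\xi}h)\ra}{4(n-3)(n-4)} .
\]
So $\int S\psi$ is a positive multiple of $Q_p(h,L_{Z_\xi}h)$, up to $O(a^3)$. Testing \eqref{weak} against $\tilde\psi$ yields
\begin{equation}\label{bal}
c\,Q_p(h,L_{Z_\xi}h)+m_\infty=o(\mathfrak m),\qquad c>0 .
\end{equation}
By \eqref{weak} and \eqref{bal}, $\mathfrak m\le Ca^2+o(\mathfrak m)$. Both claims follow.
\end{proof}

\subsection{A three-spheres inequality}
Near $\infty$ we use the coordinate $z=(x-\xi)/|x-\xi|^2$, and we write
\begin{equation}\label{z}
\hat g=4\lambda^2v^{-2}|dz|^2(1+h),\qquad v=e^w,\qquad w=\log(1+\lambda^2|z|^2)+\omega ,
\end{equation}
where $\omega=-\frac2{n-2}\log u$. For $|z|\le C/\lambda$ we have $\varrho\asymp\lambda(1+|z|)$ and $|\p_z^jh|\le C\kappa(1+|z|)^{-2-j}$.

Let $\rho$ be the distance from some point of the $z$-space. We write $\avg_R$ for the mean over $\{R<\rho<2R\}$, and $\avg_R'$ for the mean against a fixed smooth radial bump function supported there. The next lemma is a perturbed form of the monotonicity of means of $k$-convex functions; compare \cite{TWH}.

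\begin{lem}\label{three}
Let $R_2\ge2R_1$. On $\{R_1\le\rho\le2R_2\}$, suppose that $v^{-2}|dz|^2(1+h)$ is admissible, that $0<v\le C$, and that $[h]=\sum_{j\le2}\rho^j|\p^jh|$ is small. Then
\[
R_1^\tau\avg'_{R_1}(1-v)\le CR_2^\tau\avg_{R_2}|1-v|+C\int_{R_1\le\rho\le2R_2}[h]\,\rho^{\tau-n}dz .
\]
\end{lem}

\begin{proof}
For $g=|dz|^2(1+h)$, admissibility gives $vA_g+\n_g^2v\in\Gamma_k$. Pair this tensor with $\phi(\rho)\rho^{2+\tau-n}\Xi$, where $\Xi$ is formed with $g$ and $\phi\ge0$ has compact support. Integrating by parts twice, we get
\[
\int(1-v)\,(\rho^{1+\tau}\phi')'\rho^{1-n}dz\le C\int[h]\,(\phi+\rho|\phi'|+\rho^2|\phi''|)\rho^{\tau-n}dz .
\]
Let $\phi=0$ for $\rho\le R_1$. On $(R_1,R_2)$ let $(\rho^{1+\tau}\phi')'$ be a bump function of integral one, supported in $(R_1,2R_1)$. Then $0\le\phi\le CR_1^{-\tau}$. Cutting $\phi$ off on $(R_2,2R_2)$ gives the result.
\end{proof}

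\section{The examples}

In Sections 4--6 we assume $N\ge8$. Write $x=(s,y)\in\R^4\times\R^{n-4}$, and put
\[
r=|y|,\qquad\eta=\tau/4,\qquad Y=s_1\p_{s_2}-s_2\p_{s_1}.
\]
Let $L\ge20$ be a large absolute constant, and let $D\ge L+N$ be an even integer. The letter $K$ denotes constants that depend on $N$ but not on $k$.

\subsection{Model tensors}
Choose two disjoint blocks of $2\lfloor\frac{n-8}4\rfloor$ coordinates among $y_5,\dots,y_{n-4}$. Let $J_1,J_2$ be the standard complex structures on these blocks, extended by zero. The linearized curvature tensor of $Jy\otimes Jy$ is
\[
-(2J_{ij}J_{ab}+J_{ia}J_{jb}-J_{ib}J_{ja}).
\]
Its norm is comparable to $n$, and its Ricci part has bounded norm.

Let $H_1$ and $H_2$ be multiples of $J_1y\otimes J_1y\pm J_2y\otimes J_2y$. Their Weyl tensors are constant. Exchanging the blocks shows that they are orthogonal, both pointwise and for $Q_p$. By \eqref{QW} and invariance under similarities, we can choose the multiples, of size comparable to one, so that
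\[
Q_p(H_i,H_j)=c_n\lambda^4\delta_{ij},\qquad|W(H_i)|\asymp n .
\]
Let $\mathbb H=\{(s,r):r>0\}$ carry its hyperbolic distance $d$. For $f:\mathbb H\to\R^2$ put
\[
h[f]=r^{-2}(f^1H_1+f^2H_2).
\]
This construction commutes with the inversion $x\mapsto x/|x|^2$. Since $|\p H_i|\le K\sqrt n\,r$ and $|\p^2r|\le\sqrt n/r$,
\begin{equation}\label{Wf}
\Big|r^2W(h[f])-\sum f^iW(H_i)\Big|\le K\sqrt n\sum_{j\le2}|(r\p)^jf| .
\end{equation}

For $p=(s_p,y_p,\lambda)$ put $r_p=(|y_p|^2+\lambda^2)^{1/2}$ and $\bar p=(s_p,r_p)\in\mathbb H$. We call $f$ \emph{tame at $p$} if
\[
|(r\p)^jf|\le Ke^{Kd(\cdot,\bar p)}\qquad(j\le4).
\]

\begin{lem}\label{largen}
Let $f$ and $f'$ be tame at $p$. Then, uniformly as $k\to\infty$,
\[
Q_p(h[f],h[f'])=c_n(\lambda/r_p)^4\big(\la f,f'\ra(\bar p)+o(1)\big).
\]
The formula may be differentiated twice at $p$, with the same error, along translations of length $r_p$ and along the dilation about $(s_p,0)$. It remains valid if we add to $h[f]$ and $h[f']$ tensors that satisfy the tameness bounds with a sufficiently small factor, depending on $k$.
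\end{lem}

\begin{proof}
In Euclidean terms, the measure in \eqref{QW} is $U_p^{n-4}dx$. After normalization it is the law of $\xi+\lambda\mathsf Z$, where $\mathsf Z$ is a standard Gaussian vector divided by the square root of an independent $\chi^2_{n-8}$ variable. As $n\to\infty$, we have $|\mathsf Z|\to1$ in probability, and each fixed component of $\mathsf Z$ tends to $0$. Thus $(s,r)$ concentrates at $\bar p$, and $y\cdot e/r$ concentrates at $y_p\cdot e/r_p$ for every unit vector $e$.

Each fixed moment of $e^{d(\cdot,\bar p)}$ is bounded uniformly for large $n$. For the negative powers of $r$, use that the mean of the superharmonic function $|y_p+\cdot|^{-j}$ over a sphere of radius $R$ is at most $\max(|y_p|,R)^{-j}$.

By \eqref{QW} and \eqref{Wf}, the tensor $h[f]-r_p^{-2}\sum f^i(\bar p)H_i$ therefore has energy $o(c_n\lambda^4r_p^{-4})$. The formula follows from the Cauchy--Schwarz inequality.

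For the derivatives use \eqref{dPhi}. Inequality \eqref{Wf} can be differentiated twice along the stated fields, with $j\le4$ on the right. The derivatives of $r^{-2}f$ are functions of $s$, $r$ and $y\cdot e/r$, and they concentrate at the corresponding derivatives of $r_p^{-2}f(\bar p)$. So the same argument applies. The last assertion follows from \eqref{QW} and the moment bounds.
\end{proof}

Our profile is the quartic
\[
P(r)=r^2(r^2-6,\ 2).
\]
The only positive critical points of $|P|$ are a nondegenerate maximum at $r=2$, with $|P(2)|^2=128$, and a nondegenerate minimum at $r=\sqrt5$. The vector $(2,1)$ is orthogonal to $P(\sqrt5)$ but not to $P(2)$.

Fix a cutoff function $\chi$ that equals $1$ on $[0,2.02]$ and $0$ on $[2.05,\infty)$. Fix also a smooth function $\Upsilon>0$ such that
\begin{itemize}
\item $\Upsilon=1$ on $[0,2.2]$;
\item $(\Upsilon|P|)'<0$ on $(2,\infty)$;
\item $\Upsilon$ is a multiple of $r^{-4-\eta}(1+r^{-1})$ for large $r$.
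\end{itemize}
This can be done with bounds that are uniform as $\eta\to0$. For $0\le\theta\le1$ and small $\beta$ put
\[
F_{\theta,\beta}(r)=\Upsilon(\theta r)\big(P(r)+\beta\chi(\theta r)\,r^2(2,1)\big).
\]

By a \emph{perturbation} we mean a smooth tensor $G$ that is independent of $s$, is supported in $\{\frac12<r<2\}$, and involves only $ds_1$ and the $dy_i$. Let $G$ be small in $C^5$. The energy of $h[F_{\theta,\beta}]+G$ depends only on $(y_p,\lambda)$. By Lemma \ref{largen} it has exactly one critical point $p_*$ in a fixed neighborhood of $(0,2)$, and $p_*$ is a nondegenerate maximum.

Let $c_n\Psi(\theta,\beta,G)$ be the critical value. As $k\to\infty$, $\Psi$ converges in $C^1$ to the local maximum of $|P+\beta r^2(2,1)|^2$, whose derivative at $\beta=0$ is $-64$. Fix a small $\e_0>0$, independent of $k$. For $|\s|\le\e_0$ we can then define $\beta=\beta(\theta,\s,G)$ by
\begin{equation}\label{beta}
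\Psi(\theta,\beta,G)=128\,e^{2\s}.
\end{equation}
We have $|\beta|\le K\e_0$ and $|\p_\theta\beta|+|\p_\s\beta|\le K$. All derivatives of $\beta$ with respect to $\log\theta$, $\s$ and the size of $G$ are bounded.

\subsection{Critical circles}
\begin{lem}\label{circles}
There is $\Lambda\in C^\infty(\R^4)$ with the following properties, where $\varsigma=|s|^2$.
\begin{itemize}
\item[(i)] $|\Lambda-\varsigma|\le\e_0$. On $\{\varsigma\ge1\}$ the function $\Lambda-\varsigma$ is periodic in $\varsigma$, and $|\p_\varsigma\Lambda|$ is bounded independently of $\e_0$.
\item[(ii)] The critical set of $\Lambda$ is a locally finite union of circles about $0$ in the $(s_1,s_2)$-plane, and $Y\Lambda=0$ near these circles.
\end{itemize}
\end{lem}

\begin{proof}
Attach a thin $1$-handle to $\overline B_1$ inside $B_2$, to obtain $\mathsf T\cong S^1\times D^3$. Then (R5) applies to $\mathsf T$ and to $2\mathsf T\setminus\operatorname{int}\mathsf T$. After matching collars we get a function on $\R^4$ with critical circles as in (R5), and with $\Lambda(2s)=\Lambda(s)+1$ outside $\mathsf T$.

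In the quotient $S^1\times S^3$ the periodic circles form a null-homotopic link. In dimension four an isotopy moves them to circles as in (ii). A framing of such a circle is determined up to $\pi_1(SO(3))=\mathbb Z/2$. We can change its class, without changing the normal form, by a full rotation in two normal coordinates of the same sign. So the isotopy can be chosen to make $\Lambda$ invariant under $Y$ near the circles.

Lift the isotopy and cut it off near $0$. Treat the finitely many remaining circles in the same way, by a compactly supported isotopy. Change the radial variable so that the period becomes $\varsigma\mapsto\varsigma+1$ for large $\varsigma$. Finally replace $\Lambda$ by $c\Lambda(s/\sqrt c)$ with $c$ small.
\end{proof}

\subsection{The local drift}
With $\beta$ given by \eqref{beta}, put
\[
\mathcal D(\theta,\s,G)=\int\tr(E^3)\,\dv\p_{s_1}\,dv_{g_{p_*}},\qquad E=E_{p_*}\big(h[F_{\theta,\beta}]+G\big).
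\]
The reflection $s_1\mapsto-s_1$ of $G$ preserves $\beta$ and changes the sign of $\mathcal D$.

\begin{lem}\label{local}
There are finitely many perturbations, as small as we wish in $C^5$, and a number $c>0$, such that for each $(\theta,\s)\in[0,1]\times[-\e_0,\e_0]$ one of them satisfies $\mathcal D\ge c$.
\end{lem}

\begin{proof}
By continuity, compactness and reflection, it suffices to fix $(\theta,\s)$ and find an arbitrarily small $G$ with $\mathcal D\ne0$. We take $s_{p_*}=0$. Let
\[
G_0=\gamma\,ds_1\odot\mathsf v,\qquad\mathsf v=\phi(r)(y_3dy_4-y_4dy_3),
\]
where $\phi$ is a bump function with $\phi'(1)\ne0$, and $\gamma\ne0$ is small. By the symmetry $y\mapsto-y$, the point $p_*$ for $G_0$ lies on the axis $y=0$.

The tensor $G_0$ is transverse and traceless in $\R^n$, and $G_0(x,x)=0$. So it does not change the scalar curvature of $g_{p_*}$ to first order. By the formula for $\mathcal S_g$, the component $E_{p_*}(G_0)(\p_{y_3},\p_{y_4})$ is a nonzero constant multiple of
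\begin{equation}\label{E34}
(\p_3\mathsf v_4+\p_4\mathsf v_3)\,\p_{s_1}\log U_{p_*}=\phi'(r)\frac{y_3^2-y_4^2}r\,\p_{s_1}\log U_{p_*}.
\end{equation}

Now let $\phi_1(y)$ be a bump function, even in $y_2$ and supported near $e_3$. Put
\[
G_\pm=j^{-2}\cos(jy_1)\,\phi_1\,dy_2\odot(dy_3\pm dy_4).
\]
These tensors are odd under $y_2\mapsto-y_2$, and the background is even. So $\mathcal D(\theta,\s,G_0+\gamma'G_\pm)$ is a $C^1$ function of $\gamma'^2$. Its derivative at $0$ is the sum of
\[
3\int\tr\Big(E_{p_*}(G_\pm)^2\,E_{p_*}(h[F_{\theta,\beta}]+G_0)\Big)\dv\p_{s_1}
\]
and of a fixed linear function of the $1$-jet of $Q_p(G_\pm,G_\pm)$ at $p_*$. The latter accounts for the motion of $p_*$ and $\beta$.

Let $j\to\infty$. Then $G_\pm\to0$ in $W^{1,2}$, so only the Weyl part of $Q_p$ contributes to that $1$-jet, and its limit is the same for both signs. Moreover $E_{p_*}(G_\pm)=\frac{j^2}{2(n-2)}U_{p_*}^{-2}G_\pm+o(1)$ in $L^3$. The tensor $h[F_{\theta,\beta}]$ contributes nothing to the limit of the integral, by parity in $s_1$. By \eqref{E34}, the difference of the two derivatives tends to a nonzero multiple of
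\[
\int\phi_1^2\,\phi'(r)\frac{y_3^2-y_4^2}r\,(\p_{s_1}\log U_{p_*})^2\,U_{p_*}^{n-6}dx\ne0 .
\]
Fix a large $j$ and a sign for which the derivative is nonzero. Then $\mathcal D\ne0$ for all small $\gamma'\ne0$.
\end{proof}

\subsection{The distant drift}\label{distant}
Let
\[
h_0=h\Big[(r/|x|)^D|x|^{-\eta}(1+|x|^2)^{\frac{\eta-D}2}(1,0)\Big].
\]
This tensor is smooth on $\Sn\setminus\{0\}$. Let $\xi$ lie on the unit circle of the $(s_1,s_2)$-plane, and let $z$ be as in \eqref{z}. The origin $x=0$ corresponds to $z_0=-\xi$. Put $\rho=|z-z_0|$.

Let $h'$ be a smooth $Y$-invariant tensor with compact support in $\{r>0\}$. Let $B$ be the linearized Schouten tensor of $h_0+h'$ at $|dz|^2$. Then $B=O(\rho^{-2-\eta})$ near $z_0$ and $B=O(\rho^{-2-D})$ at infinity, with corresponding bounds for the derivatives. We consider continuous viscosity solutions of
\begin{equation}\label{limit}
\n^2V+\e B\in\p\Gamma_k\ \text{ in }\R^n\setminus\{z_0\},\qquad V\to0\ \text{ at infinity}.
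\end{equation}
We say that $V$ has \emph{mass} $m>0$ if $\rho^\tau V\to-m$ uniformly on some sequence of spheres shrinking to $z_0$.

\begin{lem}\label{far}
One can choose $h'$, as small as we wish in $C^5$, so that the following holds whenever $\e/m>0$ is sufficiently small. Every solution of \eqref{limit} of mass $m$ is smooth and satisfies $T_{k-1}(\n^2V+\e B)>0$. Moreover
\[
\mathcal J(V)=\lim_{R\to\infty}\int_{|z|=R}T_k(\n^2V+\e B)(Y,\nu)
\]
exists and is nonzero, and its sign does not depend on $V$, $m$, $\e$ or $\xi$.
\end{lem}

\begin{proof}
By homogeneity and rotation we take $m=1$ and $\xi=e_1$. Put $V_0=-\rho^{-\tau}$. Let $b<0$ be the radial function that vanishes at infinity and has $m_b=\rho^{\tau-\eta}/(1+\rho^{\tau-\eta})$. Then $|b|\asymp\min(\rho^{-\eta},\rho^{-\tau})$.

By \eqref{radial}, for $m'$ near $1$ the function $m'V_0+C\e b$ is a strict subsolution, and $m'V_0-C\e b$ is a strict supersolution. Comparison outside the shrinking spheres gives $|V-V_0|\le C\e|b|$. By (R3) and Schauder theory, $V$ is smooth and
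\[
|\n^j(V-V_0)|\le C\e|b|\rho^{-j}\qquad(j\le3).
\]
In particular $T_{k-1}>0$. As $\e\to0$, the quotient $(V-V_0)/\e$ converges to a solution of $\la\Xi,\n^2V_1+B\ra=0$ with $|V_1|\le C|b|$. This solution is unique, by comparison with $\rho^{-\tau}$.

The term $\e B$ does not contribute to the flux as $R\to\infty$. The tensor $T_k(\n^2V)$ is divergence free. The field $Y$ is conformal, with $\dv Y=-2nz_2$. Near $z_0$ it is a rotation up to $O(\rho^2)$, and $V$ is asymptotically radial, so the flux through small spheres tends to $0$. Therefore
\[
\mathcal J=-2(n-k)\int z_2\,\s_k(\n^2V)=2(n-k)\int z_2\big(\s_k(\n^2V+\e B)-\s_k(\n^2V)\big).
\]
By dominated convergence, $\mathcal J=2(n-k)(\e\mathcal J_1+\e^2\mathcal J_2)+o(\e^2)$. The coefficients depend only on $B$, and
\[
\mathcal J_2=\int z_2\Big(\s_k''(\n^2V_1,B)+\tfrac12\s_k''(B,B)\Big),
\]
where the second derivative $\s_k''$ is taken at $\n^2V_0$. This is a quadratic form in the tensor $h_0+h'$. It therefore suffices to find $h'$ such that $\mathcal J_2\ne0$ for $h'$ alone. A generic small multiple of this $h'$ then proves the lemma.

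Use the coordinates $x'=x/|x|^2$, and let $(\mathsf r,\vartheta)$ be polar coordinates in the $(s_1',s_2')$-plane. In these coordinates $\rho=|x'-\xi|^{-1}$ and $z_2=s_2'/|x'-\xi|^2$, and $\nu$ is parallel to $x'-\xi$. Take
\[
h'=j^{-2}\cos(jy_1')\,\phi\;\mathsf e,\qquad\mathsf e=(d\mathsf r+\mathsf r\,d\vartheta)\odot dy_2' .
\]
Here $\phi$ is an invariant bump function near the circle $\{\mathsf r=2,\ s_3'=s_4'=0,\ y'=e_3\}$.

As $j\to\infty$ we have $B=\cos(jy_1')B_0+O(1/j)$, where $B_0=c|x'-\xi|^4\phi\,\mathsf e$. Let $\mathsf n$ be the unit normal of the level sets of $y_1'$, and put $\gamma=\la\Xi,B_0\ra/\Xi(\mathsf n,\mathsf n)$. Subtracting the corresponding oscillating function from $V_1$ leaves a right-hand side of size $O(1/j)$. Hence $\n^2V_1=-\gamma\cos(jy_1')\,\mathsf n\otimes\mathsf n+o(1)$ in $L^2_{\rm loc}$. Since $\s_k$ is affine in rank-one directions,
\[
\mathcal J_2\to\frac14\int z_2\,\s_k''\big(B_0-\gamma\,\mathsf n\otimes\mathsf n,\ B_0-\gamma\,\mathsf n\otimes\mathsf n\big).
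\]

Now let $\phi$ concentrate on the circle. There $\mathsf e(\nu,\nu)=0$, so $\gamma=0$. At the matrix $I-\frac nk\nu\otimes\nu$,
\[
\tfrac12\s_k''(\mathsf e,\mathsf e)=c'|\mathsf e|^2-\tfrac nk\tbinom{n-3}{k-3}|\mathsf e\nu|^2 .
\]
This follows from the identity $\s_k(A-c\,\nu\otimes\nu)=\s_k(A)-c\,T_{k-1}(A)(\nu,\nu)$. Up to positive factors that are even in $\vartheta$, we have $z_2=\sin\vartheta$ and $|\mathsf e\nu|^2=(2-\cos\vartheta+\sin\vartheta)^2$. The odd terms integrate to zero. What remains is a nonzero multiple of the integral of $(2-\cos\vartheta)\sin^2\vartheta$ against a positive weight.
\end{proof}

\subsection{The metrics}
Fix $h'$ as in Lemma \ref{far}, and a list of perturbations as in Lemma \ref{local}, all sufficiently small in terms of $k$. Reflecting the list if necessary, we arrange that
\begin{equation}\label{signs}
\text{$\mathcal D$ and $\mathcal J$ have opposite signs.}
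\end{equation}
A small number $\e>0$ will be fixed in Lemma \ref{deep}. The last parameter is $\delta\to0$. Put
\[
t=\delta^{2D+20},\qquad t_1=t\delta^{-\tau-\eta},\qquad\kappa=t\delta^{-9},\qquad R_\delta=(\delta^2+|x|^2)^{1/2},\qquad\tilde r=r/\delta^2 .
\]
Let $\theta(s)=\exp(-|s|^2/(1-|s|^2))$ for $|s|<1$, and $\theta(s)=0$ otherwise. Define an amplitude $\theta_*$, supported in $\{|s|\le s_*\}$, by
\[
\theta_*=\theta^{N/2-4},\ \ s_*=1\quad\text{if }N>8;\qquad\theta_*(s)=\theta(s/2),\ \ s_*=2\quad\text{if }N=8 .
\]
Let $f=f_0+f_1$, where
\begin{align*}
f_0&=\e t\,(r/R_\delta)^DR_\delta^{-\eta}(1+|x|^2)^{\frac{\eta-D}2}(1,0),\\
f_1&=t_1(\delta/R_\delta)^L\theta_*\,\chi(r)\,\Upsilon(\tilde r)\,\tilde r^2\Big[(\tilde r^2,0)+\theta^2\big((-6,2)+\beta(s)\chi(\tilde r)(2,1)\big)\Big].
\end{align*}

It remains to specify $\beta(s)$. At heights $r\asymp\delta^2\theta$, the function $f_1$ is asymptotic to $\alpha F_{\theta,\beta}(r/\delta^2\theta)$, where
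\[
\alpha(s)=t_1(1+|s|^2/\delta^2)^{-L/2}\,\theta_*\theta^4 .
\]
Put $\varsigma=\log(t_1/\alpha)$. The map $s\mapsto\hat s=\sqrt\varsigma\,s/|s|$ is an $O(4)$-equivariant diffeomorphism from the unit ball onto $\R^4$. We use it to pull back the function $\Lambda$ of Lemma \ref{circles}. Give $\R^4$ a metric that equals $d\varsigma^2+g_{S^3}$ for $\varsigma\ge1$. Then the $j$-th derivatives of this map are $O(\ell^{-j})$, where
\[
\ell(s)=(\delta+|s|)(1-|s|)^2 .
\]

For each critical circle choose a $Y$-invariant bump function $\zeta_i(\hat s)$ that equals $1$ near it. We choose these periodically, with disjoint supports away from $\{s_1=s_2=0\}$. Both $\theta$ and $\s=\varsigma-\Lambda$ are constant on the $i$-th circle. If $\delta^2\theta\ge t^n$ there, let $G_i$ be the member of our list associated with $(\theta,\s)$. Otherwise let $G_i=0$. Put
\[
G_s=\sum_i\zeta_i(\hat s)G_i,\qquad\beta(s)=\beta(\theta,\varsigma-\Lambda,G_s),\qquad h_*=\alpha(s)\,G_s(y/\delta^2\theta).
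\]
In $h_*$ we replace $ds_1$ by the unit covector in the direction of $Y$. Our metric is
\begin{equation}\label{metric}
g_\delta=g_{(0,1)}(1+h),\qquad h=h[f]+\e th'+h_* .
\end{equation}
By \eqref{beta}, the model obtained by freezing $s$ has the critical value
\begin{equation}\label{ridge}
c_n\alpha^2\Psi=128\,c_nt_1^2e^{-2\Lambda}.
\end{equation}

\begin{lem}\label{props}
For small $\delta$ the tensor $h$ is smooth on $\Sn$, it vanishes to second order on $\R^4\cup\{\infty\}$, and $\|h\|_{C^4}\le C\kappa$. Away from the origin, $h/t\to\e(h_0+h')$ in $C^4$. Moreover $|(r\p)^jf|\le K|f|$ for $j\le5$, and $h-h[f]$ satisfies the same bounds with a small constant in place of $K$.
\end{lem}

\begin{proof}
Only finitely many $G_i$ are nonzero. The derivatives of $\beta$ are $O(\ell^{-j})$, so $\theta^2\beta$ extends smoothly by zero. Thus $f/r^2$ is smooth on $\R^n$, and inversion shows that $h$ is smooth at $\infty$.

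Since $\alpha\le t_1\theta^4$, the derivatives of order at most four of $h[f_1]+h_*$ are $O(t_1\delta^{-8}(\delta/R_\delta)^L)$. This gives the bound and the convergence.

The square bracket in $f_1$ has size comparable to $\tilde r^2+\theta^2$. Its derivatives $(r\p_s)^j$ are $O(\delta\tilde r\theta)$, and hence negligible. If $r\le(s_*-|s|)^2$, then $|(r\p)^j\theta_*|\le K\theta_*$. Otherwise $|(r\p)^j\theta_*|\le Cr^D$, so that $f_1$ and its scaled derivatives are $o(|f_0|)$. The latter is also true where $\chi(r)\ne1$. All other factors have bounded logarithmic derivatives.

Finally, the first component of $f_1$ is negative only where $\tilde r\le3\theta$, and there $f_0=o(|f_1|)$. So $|f|\asymp|f_0|+|f_1|$, and the last assertions follow.
\end{proof}

In particular $f/|f(\bar p)|$ is tame at every $p$. If $\lambda\asymp r_p$, then \eqref{H} holds with $a=|f(\bar p)|$, and $a\le C\kappa\lambda^2$.

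\section{The fine balancing condition}

In this section $h$ is given by \eqref{metric}, $\delta\to0$, and $\hat g$ is a sequence of solutions as in Subsection \ref{highest}. We assume that
\begin{equation}\label{standing}
\lambda\asymp r_p,\qquad a=|f(\bar p)|,\qquad a^2=o(\lambda^N),
\end{equation}
and that one of the following holds:
\begin{itemize}
\item[(S)] $a\ge t^{2+5N}$;
\item[(D)] $\lambda\le t^{10}$, $|s_p|\to1$ and $a\ge t^2\lambda^{N/2}$.
\end{itemize}

\subsection{$C^0$ estimates}
\begin{lem}\label{one}
$u\to1$ uniformly on $\Sn$.
\end{lem}

\begin{proof}
By \eqref{green}, \eqref{phi1} and Proposition \ref{rough}, $u\ge1-o(1)$. Suppose that $\max u=u(z_1)\ge1+c$. Put $R_1=1+|z_1|$ and $A=u(z_1)^{2/(n-2)}$. By \eqref{top}, $\lambda R_1\to0$ and $A\le C(\lambda R_1)^{-2}$.

By (R1), $u-1\ge cA^{(n-2)/2}$ on a ball about $z_1$ of radius $R'=c\min(R_1,(\lambda A)^{-1})$. By \eqref{green}, the Newtonian potential of $\mu$ has a comparable lower bound there. Being superharmonic, this potential is at least $c(A^{1/2}R'/R_1)^{n-2}\ge c$ on $\{|z|\le2R_1\}$. Thus $v\le1-c$ on that ball.

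Apply Lemma \ref{three} with $R_2=\s/\lambda$, where $\s=\max(a^{2/n},2\lambda R_1)$. By \eqref{green} and \eqref{phi1},
\[
\avg_{R_2}|1-v|\le C(\s^2+a^2\s^{2-n}+\kappa R_2^{-2})\le C(\s^2+\kappa R_2^{-2}).
\]
We obtain $c\le(a^2/\lambda^N)^{1/k}+(\lambda R_1)^2+\kappa$. The right side tends to zero, a contradiction.
\end{proof}

In case (D) let $z_0$ be the point corresponding to $x=0$. Put $\rho=|z-z_0|$, $t_0=t\delta^{-\tau}$, $\hat r=(r^2+\delta^4)^{1/2}$, and
\[
\pi=t_0(\delta/\hat r)^\eta(\delta/R_\delta)^L .
\]
For $|z|\le1/r_p$ and $j\le4$ the definitions give
\begin{equation}\label{hD}
|\p_z^jh|\le\begin{cases}C\big(\pi\hat r^{-j}+\e tR_\delta^{-\eta-j}\big),&|x|\le\frac12,\\[2pt](C\e+o(1))\,t\,(1+|z|)^{-2-j},&|x|\ge\frac14.\end{cases}
\end{equation}
Here $C$ depends neither on $\e$ nor on the sequence of solutions.

We have $\omega\le C(|\varphi_1|+a^2)$, and $\varphi_1$ is bounded by a Newtonian potential of the curvature. So \eqref{hD} gives
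\begin{equation}\label{upper}
\omega\le(C\e+o(1))\,t\min(\rho^{-\eta},\rho^{-2})+Ca^2\qquad\text{for }c\le\rho\le1/r_p .
\end{equation}
In the same way, the $L^2$ mean of $\omega_+$ over $\{\rho\le\delta\}$ is $O(t_0)$. Over a shell of radius $R\in[\delta,1]$ it is $O(t_0(\delta/R)^L+tR^{-\eta})$.

\begin{lem}\label{barrier}
We have $|\omega|\le C\kappa$. In case (D) there is $\gamma>0$ such that
\[
\omega\ge-Ct(\delta+\rho)^{-\tau}-C\pi1_{\{|x|\le1/2\}}\qquad\text{for }|z|\le\gamma/\lambda ,
\]
where $C$ depends neither on $\e$ nor on the sequence.
\end{lem}

\begin{proof}
The upper bound follows from \eqref{green} and \eqref{phi1}. On $\{\varrho\ge c\}$ we have $|\omega|\le C\kappa\lambda^2$, by the interior estimates for $\varphi_2$. So we may assume that $\lambda\to0$, and we work on $\{|z|\le\gamma/\lambda\}$ with $\gamma$ small.

By \eqref{radial}, the functions
\[
b_\s=-(1+|z|^2)^{-\s/2}\quad(0<\s<\tau),\qquad b_*=-2(1+|z|^2)^{-\tau/2}+\tfrac12(1+|z|^2)^{-\tau}
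\]
have Hessians in $\Gamma_k$. The margins are at least $c(1+|z|)^{-2-\s}$ and $c(1+|z|)^{-2-2\tau}$, respectively. Put $\bar b=b_*+\lambda^{\tau/2}b_{\tau/2}$.

For the first claim take $b=C\kappa\bar b$. For the second take
\[
b=-C_1\phi\pi+C_2t_0\,b_*\Big(\frac{z-z_0}\delta\Big)+C_2t\delta^{-\eta}\phi\,b_\eta\Big(\frac{z-z_0}\delta\Big)+C_3t\bar b,\qquad1\ll C_1\ll C_2\ll C_3 ,
\]
where $\phi$ is a cutoff function between $|x|=\frac14$ and $|x|=\frac12$.

Since $\eta<(N-4)/k$, the Hessian of $-\hat r^{-\eta}$ lies in $\Gamma_k$ with margin $c\hat r^{-2-\eta}$. So the first term of $b$ has margin $cC_1\pi\hat r^{-2}$ where $\hat r\le cR_\delta$ and $|x|\le\frac14$. Where $\hat r\ge cR_\delta$, it is absorbed by the second term. The errors caused by $\phi$ are absorbed by the last term.

By \eqref{H} and \eqref{hD}, in both cases the margin of $\n^2b$ dominates
\[
\sum_{j\le2}(1+|z|)^{j-2}|\p^jh|+|h||\n^2b|+|\p h||\n b|+|\n b|^2+\lambda^2\big(|b|+|z||\n b|\big).
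\]
The last group of terms is controlled by $\lambda^{\tau/2}b_{\tau/2}$, because $\gamma$ is small. For $0\le\s\le\sup|\omega|=o(1)$ put
\[
w_\s=\log(1+\lambda^2|z|^2)+b-\s\big(2-\gamma^{-2}\lambda^2|z|^2\big).
\]
With $g=|dz|^2(1+h)$ we conclude that $\mathcal S_g[w_\s]-2\lambda^2e^{-2w_\s}g\in\Gamma_k$.

On the other hand $\s_k(\mathcal S_g[w])=\s_k(2\lambda^2e^{-2w}g)$. So $w_\s$ cannot touch $w$ from below at an interior point. We have $w_\s<w$ on the boundary for every $\s$, and everywhere for the largest $\s$. Decreasing $\s$ to $0$ gives $\omega\ge b$.
\end{proof}

\subsection{$C^2$ estimates in the degenerate region}
We first prove a H\"older estimate by the method of Ishii--Lions \cite{IL}. Put $\mathsf F(A)=\sup\{\s:A-\s I\in\Gamma_k\}$.

\begin{lem}\label{holder}
If $V\in C^2(\overline B_2)$ and $|V|+|\mathsf F(\n^2V)|\le1$, then $[V]_{C^{1/2}(B_1)}\le C(n,k)$.
\end{lem}

\begin{proof}
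Otherwise, for some $x_0\in B_1$ and some large $C_0$, the function
\[
V(x)-V(x')-4C_0|x-x'|^{1/2}-16|x-x_0|^2
\]
has a positive interior maximum. At the maximum put $A=\n^2V(x)-32I$, $A'=\n^2V(x')$ and $e=(x-x')/|x-x'|$. Then
\[
A(\zeta+\s e,\zeta+\s e)\le A'(\zeta,\zeta)-C_0\s^2\qquad(\zeta\in\R^n,\ \s\in\R).
\]
In particular $A\le A'$, and $e$ does not lie in the negative eigenspace $\mathsf N$ of $A'$. A unit vector $\zeta+\s e\perp\mathsf N$ with $\zeta\in\mathsf N$ has $|\s|\ge1$. So the trace of $A$ on $\mathsf N+\R e$ is at most $\tr_{\mathsf N}A'-C_0$. Hence the ordered eigenvalues satisfy $a_j\le a_j'$ for all $j$, and $a_i\le\min(a_i',0)-C_0/n$ for some $i$.

The vector $\tilde a=(a_j+34)_j$ lies in $\Gamma_k$. So it has $k$ positive entries, with indices in a set $S$. Put $\s=C_0/n-34$. For $j\in S$, the vector $\tilde a+\s(e_i-e_j)$ lies between $\tilde a$ and a permutation of $\tilde a$, and hence in $\Gamma_k$. Averaging over $j$ gives $\tilde a+\s e_i\in\Gamma_k+\frac\s k1_S$. Since $1_S\in\Gamma_k$, it follows that $\mathsf F(A')\ge c\s-34>1$. This is a contradiction.
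\end{proof}

\begin{lem}\label{deep}
If $\e$ is fixed sufficiently small, the following holds in case (D). The functions $w/t$ converge in $C^2_{\rm loc}(\R^n\setminus\{z_0\})$ to a solution $V$ of \eqref{limit} to which Lemma \ref{far} applies. Moreover, put $R_*=(t/\lambda^2)^{1/(2+\tau)}$. For each fixed $C'$,
\begin{equation}\label{C2}
|\n w|\le C|z|^{-1},\qquad|\mathcal S[w]|\le Ct|z|^{-2-\tau}\qquad\text{for }2\le|z|\le C'R_* .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: a lower bound for the mass.} We claim that
\begin{equation}\label{mass}
R^\tau\avg_R|1-v|\ge c_1t\qquad(C\delta\le R\le1/\lambda),
\end{equation}
where $c_1$ depends neither on $\e$ nor on the sequence.

Use the variable $(z-z_0)/\delta$. By Lemma \ref{barrier} and the bounds for $\omega_+$, the functions $(v-1)/t_0$ converge weakly in $L^2_{\rm loc}$ to some $V'$. The spherical means of $V'$ satisfy $\limsup_{\rho\to\infty}\bar V'\le0$. Up to an isometry, $h/t_0$ converges to
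\[
h_b=h\big[c\,r^{-\eta}(1+|x|^2)^{-L/2}(1,0)\big].
\]
Let $B_b$ be the linearized Schouten tensor of $h_b$. Passing to the limit in $vA_g+\n_g^2v\in\Gamma_k$, we see that $\n^2V'+B_b$ is a measure with values in $\overline\Gamma_k$.

The linearized Cotton tensor of $h_b$ is not zero. Otherwise $W(h_b)$ would be harmonic, with decaying means, and hence zero, contrary to \eqref{Wf}. So there is a fixed test tensor that annihilates all Hessians but not $B_b$. Since $|A|\le\tr A$ on $\overline\Gamma_k$, the trace of $\n^2V'+B_b$ has mass at least $c$ in a fixed ball.

Now average over $O(n)$, which preserves the convex cone $\overline\Gamma_k$. The average of $h_b$ is radial, and hence infinitesimally conformally flat. So the average of $B_b$ is the Hessian of a radial function $b=O(\rho^{-L})$. By \eqref{radial}, $m_{\bar V'+b}$ is nondecreasing. By the bound for the trace, it is eventually at least $c$. Therefore $\bar V'\le-c\rho^{-\tau}$ for large $\rho$.

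Apply Lemma \ref{three} with $R_1=C_0\delta$. Its left side is at least $ct$. By \eqref{hD}, its last term is at most $Ct(C_0^{\tau-L}+\e+o(1))$. This proves \eqref{mass}, if $C_0$ is large and $\e$ is small.

\emph{Step 2: compactness.} Consider a shell of radius $R\in[c,C'R_*]$, rescaled to unit size, and put $\gamma=tR^{-\tau}$. By Lemma \ref{barrier}, \eqref{hD} and \eqref{upper}, the quantities $w$, $\|h\|_{C^4}$ and $\s_k^{1/k}(\mathcal S[w])$ are $O(\gamma)$ there. By (R1), $|\n^2w|\le C$. Interpolation then gives $|\n w|^2\le C\gamma$.

Hence $|\mathsf F(\n^2w/\gamma)|\le C$, and Lemma \ref{holder} bounds $w/\gamma$ in $C^{1/2}$. So these functions converge locally uniformly to viscosity solutions of the limiting equations.

\emph{Step 3: the limits for $R\to\infty$.} Let $c_0=\lim(R/R_*)^{2+\tau}$. The limit $\tilde V$ is a $k$-convex solution of $\s_k(\n^2\tilde V)=\s_k(2c_0I)$ on $\R^n\setminus\{0\}$, and
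\[
-C\rho^{-\tau}\le\tilde V-c_0\rho^2\le0 .
\]
Take a half-space that contains $0$ in its interior, and let $\s>0$. In it, compare the subsolution $\tilde V-c_0\rho^2-\s\rho^{-\tau}$ with the reflection of $\tilde V-c_0\rho^2$; see \cite{CIL}. Let $\s\to0$, and let the boundary of the half-space tend to $0$. This shows that $\tilde V-c_0\rho^2$ is radial and nondecreasing.

Comparison with the radial solutions on annuli now gives $(\tilde V')^k=(2c_0\rho)^k+c_2\rho^{k-n}$ with $c_2\ge0$. If $c_0=0$, then $c_2>0$ by \eqref{mass}. In either case $T_{k-1}(\n^2\tilde V)>0$. By (R3) the convergence takes place in $C^2$.

\emph{Step 4: the limit for bounded $R$.} By Lemma \ref{props}, $w/t$ converges to a solution $V$ of \eqref{limit}. The bounds in Step 2 are invariant under scaling. So a sequence of rescalings $R^\tau V(z_0+R\,\cdot)$ with $R\to0$ converges. As in Step 3, its limit is $-m\rho^{-\tau}$, and $m\ge c_1$ by \eqref{mass}.

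For small $\e$, Lemma \ref{far} therefore applies to $V$, and (R3) gives convergence in $C^2$. Steps 3 and 4 cover every sequence of radii, so \eqref{C2} follows.
\end{proof}

\subsection{The Kazdan--Warner identity}
Let $X$ be a conformal vector field on $\R^n$ that is affine and has bounded coefficients. Put
\[
\|X\|=\sup|X|_{g_p}\le C/\lambda,\qquad a_X=\|L_Xh\|_{W^{2,4}(g_p)},\qquad E=E_p(h).
\]

\begin{prop}\label{fine}
We have
\begin{equation}\label{fine1}
Q_p(h,L_Xh)=o(aa_X+a^2).
\end{equation}
Suppose in addition that $a_Y\le a^{10}$ and $\|Y\|\asymp|s_p|/\lambda\to\infty$. Then, with a constant $c>0$,
\begin{equation}\label{fine2}
c\int\tr(E^3)\dv Y\,dv_{g_p}+o(a^3\|Y\|)=\begin{cases}0&\text{in case (S)},\\ t^k\lambda^N(\mathcal J(V)+o(1))&\text{in case (D)}.\end{cases}
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the uniformly elliptic region.} In case (S) put $\varrho_1=\kappa^{1/3}$. In case (D) put $\varrho_1=C_0\lambda R_*$ with $C_0$ large, so that $\varrho_1^n\asymp t^k\lambda^N$. For large $k$ we have
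\begin{equation}\label{rho1}
\varrho_1^n\le a^{10}\ \text{ in case (S)},\qquad\varrho_1^n=o(a^2)\ \text{ in case (D)}.
\end{equation}
Let $\mathsf d$ be the $g_p$-distance from $\infty$, and put $\Omega=\{\mathsf d\ge\varrho_1\}$.

On $\{\mathsf d\ge\varrho_1/4\}$ the quantities $\omega/\mathsf d^2$ and $\mathsf d^{j-2}|\n^jh|$ are small. This follows from Lemma \ref{barrier}, \eqref{upper} and \eqref{H}. By (R3), $\hat E$ and $\mathsf d^{j-2}|\n^j\varphi|$, $j\le2$, are small on $\{\mathsf d\ge\varrho_1/2\}$. The same holds for $\varphi_1$, by \eqref{phi1}.

Cut $\varphi_2$ off between $\mathsf d=\varrho_1/2$ and $\mathsf d=\varrho_1$, and apply the $W^{2,q}$ estimate to $\mathcal L\varphi_2=\mu-\tilde\mu$. The commutator terms are bounded. The part of $\mu$ that is quadratic in $\varphi_2$ is absorbed, by \eqref{expand}. With \eqref{Etilde} this gives
\begin{equation}\label{Lq}
\|\hat E-E\|_{L^q(\Omega)}\le C(a^2+\varrho_1^{n/q})\qquad(2\le q\le8).
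\end{equation}
The Cotton tensor of $\hat g$ is $C_{g'}+W*\n\omega$. In $L^8(\Omega)$ it therefore equals the linearized Cotton tensor of $h$, up to $o(a)$.

\emph{Step 2: the identity on $\Omega$.} We have $T_k(A_{\hat g})=\sum_j\gamma_jT_j(\hat E)$, where $\gamma_j=2^{j-k}\binom{n-1-j}{k-j}$. Since $\s_k(\hat g)$ is constant,
\begin{equation}\label{KW}
\int_{\p\Omega}T_k^\circ(X,\nu_\Omega)=\frac12\int_\Omega\la T_k^\circ,L_X\hat g\ra+\sum_{j=2}^k\gamma_j\int_\Omega\la X,\dv T_j(\hat E)\ra .
\end{equation}
Both $(L_X\hat g)^\circ$ and $L_XW$ depend linearly on $L_Xh$. Also $\gamma_2/\gamma_1=2(k-1)/(n-2)$. By Lemma \ref{div} and \eqref{Lq}, the first term on the right and the term $j=2$ add up to
\[
-c\,Q_p(h,L_Xh)+o(aa_X)+O\Big(\int_{\p\Omega}|X||W|\Big),\qquad c>0 .
\]

For the terms with $j\ge3$, use \eqref{Lq} with $q=2$ and $q=16/7$, and recall that $\hat E$ is bounded on $\Omega$. On the round sphere,
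\[
\int\la X,\dv T_3(E)\ra=-\frac{n-3}{3n}\int\tr(E^3)\dv X .
\]
So these terms add up to
\[
-c'\int\tr(E^3)\dv X+o(a^3\|X\|)+O\big(a\varrho_1^{7n/8}\|X\|\big),\qquad c'>0 .
\]
Note that $a^3\|X\|\le Ca^3/\lambda=o(a^2)$.

In case (S), the boundary integrals and the last error are $O(a^6)$, by \eqref{rho1}. This proves the proposition in that case.

\emph{Step 3: case (D).} Write $\mathsf m=t^k\lambda^N$. If $\mathsf m^{7/8}=o(a^2)$, the last error is $o(a^3/\lambda)$. Otherwise $a\le C\mathsf m^{7/16}$, and the error is at most $C\mathsf m^{21/16}/\lambda=o(\mathsf m)$.

On $\p\Omega$ we have $|X|\le C\varrho_1^2/\lambda$ and $|W|\le Ct\lambda^2\varrho_1^{-4}$. Hence
\[
\int_{\p\Omega}|X||W|\le C\mathsf mR_*^{\tau-1}=o(\mathsf m).
\]

It remains to compute the left side of \eqref{KW}. We move it from $\p\Omega$ to a fixed sphere $\{|z|=R\}$. Between these spheres, in the metric $|dz|^2$,
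\[
|X|\le C|z|^2,\qquad|L_Xh|\le Ct|z|^{-1},\qquad|C_{\hat g}|\le Ct|z|^{-5}.
\]
By \eqref{C2}, the two fluxes differ by at most
\[
C\lambda^N\int_{|z|\ge R}\Big(t|z|^{-3}\big(t|z|^{-2-\tau}\big)^{k-1}+t|z|^{-1}\big(t|z|^{-2-\tau}\big)^k\Big)dz\le C\mathsf mR^{\tau-1}.
\]
The normal $\nu_\Omega$ points towards decreasing $|z|$. By Lemma \ref{deep}, the flux through $\{|z|=R\}$ equals
\[
-2^N\mathsf m\Big(\int_{|z|=R}T_k(\n^2V+\e B)(X,\nu)+o(1)\Big).
\]
So the left side of \eqref{KW} is $O(\mathsf m)=o(a^2)$, which proves \eqref{fine1}. For $X=Y$ we let $R\to\infty$ and obtain \eqref{fine2}.
\end{proof}

\section{Proof of Theorem \ref{neg}}

By Lemma \ref{props}, $g_\delta$ tends to the round metric in $C^4$. Suppose that, for a sequence $\delta\to0$, some metric $\hat g$ conformal to $g_\delta$ has constant $\s_k$-curvature. At a maximum of the conformal factor we have $A_{\hat g}\ge A_{g_\delta}>0$. So the constant is positive, and $\hat g$ is admissible by connectedness. After scaling, $\hat g$ solves \eqref{eq}, and the maximum of the conformal factor is bounded below.

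Rescaling at this maximum gives points $p$ for which \eqref{top} holds. If the solutions concentrate at $\infty$, we use the coordinates $x/|x|^2$. Near their origin $f$ is $r^D$ times a smooth nonvanishing function, and one of the first two cases below applies. Otherwise $\xi$ and $\lambda$ are bounded. Put $\tilde r_p=r_p/\delta^2$.

\medskip
\noindent{\bf Case 1: $\lambda/r_p\to0$.}
We remove the $1$-jet of $h$ at $\xi$ by a quadratic change of coordinates, cut off in $B(\xi,r_p/2)$. Then \eqref{H} holds with $a=|f(\bar p)|(\lambda/r_p)^2$. At the scale $\lambda$, the tensor $h/a$ converges to a homogeneous quadratic polynomial $h_\infty$. By \eqref{Wf} and Lemma \ref{props}, $W(h_\infty)\ne0$. Hence
\[
Q(h_\infty,L_{Z_\xi}h_\infty)=2Q(h_\infty,h_\infty)>0 ,
\]
which contradicts Proposition \ref{rough}.

\medskip
From now on $\lambda\asymp r_p$ and $a=|f(\bar p)|$. After a dilation about $(s_p,0)$, the tensor $h/a$ converges to $h[f_\infty]$ plus a small tensor, where $f_\infty$ is tame. We apply Lemma \ref{largen} to such limits.

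\medskip
\noindent{\bf Case 2: $\tilde r_p\le2.1$, and $\tilde r_p/\theta(s_p)$ tends to $0$ or to $\infty$.}
This includes $\theta(s_p)=0$. The limit $f_\infty$ is independent of $s$. Near $\bar p$ it is either $r^2$ times a constant vector, or $(c_1r^4+c_2r^D,0)$ with $c_1,c_2\ge0$. Thus $r\p_r|f_\infty|^2\ge4|f_\infty|^2$ at $\bar p$. Lemma \ref{largen} gives $\lambda\p_\lambda\Phi>0$ in the limit. This again contradicts Proposition \ref{rough}.

\medskip
In the remaining cases Section 5 applies, as we now check. If $\tilde r_p\ge2.1$, then $\lambda\ge c\delta^2$ and $t^2\le a\le Ct_1$. So \eqref{standing} and (S) hold. If $\tilde r_p\asymp\theta(s_p)$, then $a\asymp\alpha(s_p)$, and hence
\[
t^2\lambda^{N/2}\le a\le Ct_1\delta^{-N}\lambda^{N/2}.
\]
So \eqref{standing} holds, with (S) if $\lambda\ge t^{10}$ and with (D) otherwise.

\medskip
\noindent{\bf Case 3: $\tilde r_p\ge2.1$.}
We find a dilation $X$ with the following three properties:
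\begin{itemize}
\item $a+a_X\le C|Xf(\bar p)|$;
\item the limit of $Xf/|Xf(\bar p)|$ is tame;
\item $\la f,Xf\ra\le-K^{-1}|f||Xf|$ at $\bar p$.
\end{itemize}
Lemma \ref{largen} then gives $Q_p(h,L_Xh)\le-ca|Xf(\bar p)|$, contrary to \eqref{fine1}.

Suppose first that $s_p\to0$ and that $\tilde r_p$ is bounded. Let $X$ be the dilation about $(s_p,0)$. The limit profile is $F=F_{1,\beta}$. The scaled derivatives of $rF'$ are bounded by $K(\eta+(1+r)^{-1})|F|$. By the choice of $\Upsilon$,
\[
\la F,rF'\ra\le-K^{-1}\big(\eta+(1+r)^{-1}\big)|F|^2\qquad(r\ge2.1).
\]
This gives the three properties.

Otherwise take $X=x\cdot\p$. Where $\tilde r\ge2.05$ and $\chi(r)=1$,
\[
-Xf=m_0f_0+m_1f_1+O(\tilde r^{-2}|f_1|),
\]
with an absolute constant in the error. Here
\begin{align*}
m_0&=\eta+(D-\eta)\frac{|x|^2}{1+|x|^2}-(D+\eta)\frac{\delta^2}{R_\delta^2},\\
m_1&=L\frac{|x|^2}{R_\delta^2}+|X\log\theta_*|-4-\frac{\tilde r\Upsilon'(\tilde r)}{\Upsilon(\tilde r)} .
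\end{align*}
If $\tilde r_p\to\infty$, the last two terms of $m_1$ add up to $\eta+o(1)$, and the error disappears. If $\tilde r_p$ is bounded, then $s_p\not\to0$. So $m_1\ge L/2$, and this dominates the error because $L$ is large.

The negative term of $m_0$ survives only if $|\bar p|=O(\delta)$. In that case $f_0=o(|f_1|)$, since $\eta<\tau$. If $r_p/(s_*-|s_p|)^2\not\to0$, then $f_1$ and $Xf_1$ are negligible. Otherwise $\theta_*$ is asymptotically constant at the scale $r_p$. Whenever $f_0$ and $f_1$ both survive, they are asymptotically parallel to $(1,0)$.

Thus the surviving coefficients $m_i$ are positive and have bounded logarithmic derivatives. In the region $\tilde r\le2.05$, the derivatives of $\theta$, $\beta$ and $h_*$ are controlled by the size of $f_1$ at height $\tilde r=2.1$, because $\theta(1-|s|)^{-2}$ is bounded. The three properties follow.

\medskip
\noindent{\bf Case 4: $\tilde r_p\le2.1$ and $\tilde r_p/\theta(s_p)\to r_\infty\in(0,\infty)$.}
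At the scale $\delta^2\theta(s_p)$, the tensor $h/\alpha(s_p)$ converges to a model $h[F_{\theta,\beta}]+G$. Apply \eqref{fine1} to $Z_\xi$ and to the fields $\lambda\p_{y_i}$. We see that $p$ converges to a critical point of the energy of this model.

We have $\Upsilon(\theta r)=1$ near $r_\infty$, and $\beta$ is small. By Lemma \ref{largen}, the critical point is close to the axis, and $r_\infty$ is close to $2$ or to $\sqrt5$.

Suppose that $r_\infty$ is close to $\sqrt5$. Then $\theta(s_p)\le0.95$, so $\varsigma(s_p)\to\infty$. Let $X$ be the translation in the direction of $s_p$, normalized by $X\varsigma(s_p)=1$. Then $a_X\le Ca$, and $Xf/\alpha$ converges to
\[
-F+c_1(r\p_r-\theta\p_\theta)F+c_2\,\p_\beta F,\qquad F=F_{\theta,\beta}.
\]
By Lemma \ref{circles}(i), $c_1$ and $c_2$ are bounded independently of $\e_0$ and $k$. At $r=\sqrt5$ and $\beta=0$, the last two terms are orthogonal to $F$. For small $\e_0$ and large $k$, Lemma \ref{largen} therefore gives $Q_p(h,L_Xh)\le-ca^2$. This contradicts \eqref{fine1}.

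So $p$ converges to the point $p_*$ of the model. Let $X$ be a rotation of $\R^4$ about $0$, or a translation of $\R^4$ of length $\ell(s_p)$. Then $a_X\le Ca$. To leading order, $L_Xh$ is the derivative along $X$ of the model frozen at $s$, together with a rotation of the covector $ds_1$. That rotation does not change the energy. At a critical point, the derivative of the energy equals the derivative of the critical value. Hence, by \eqref{ridge},
\[
Q_p(h,L_Xh)=-Q_p(h,h)\big(X\Lambda(s_p)+o(1)\big).
\]
The images of these fields under $s\mapsto\hat s$ span the tangent space at $\hat s_p$ uniformly. So \eqref{fine1} gives $|d\Lambda|(\hat s_p)\to0$. By periodicity, the distance from $\hat s_p$ to some critical circle, say the $i$-th, tends to zero.

Near that circle $\Lambda$, $\beta$ and $h_*$ are invariant under $Y$. Hence $L_Yh=0$ for $|x-\xi|\le c\ell(s_p)$. The complement of this ball has $g_p$-volume at most $C(\lambda/\ell)^n\le C\lambda^{n/2}$. Since $a\ge\lambda^K$, H\"older's inequality gives $a_Y\le a^{10}$. Thus \eqref{fine2} applies.

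If $G_i\ne0$, the left side of \eqref{fine2} is a positive multiple of $a^3\|Y\|(\mathcal D+o(1))$, where $|\mathcal D|\ge c$. By \eqref{signs}, the right side is zero or has the opposite sign. This is impossible.

If $G_i=0$, then $\lambda\le Ct^n$, so we are in case (D). The left side is $O(\lambda^{3N/2-1})=o(t^k\lambda^N)$, whereas $\mathcal J(V)\ne0$. This is impossible too.

All cases lead to a contradiction, and Theorem \ref{neg} is proved.\qed

\section{Proof of Theorem \ref{pos}}

We start with a rigidity lemma, which takes the place of the positive mass theorem.

\begin{lem}\label{rigid}
Let $(M_0,g_0)$ be complete and scalar-flat, with one end on which $g_0=|dz|^2+O(|z|^{-2})$, with corresponding bounds for the derivatives. Let $g_j\to g_0$ locally smoothly be scalar-flat metrics, and let $v_j^{-2}g_j$ be admissible. Suppose that the $v_j$ are locally uniformly bounded and converge in $L^1_{\rm loc}$ to a function $v\le1$ with
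\[
\psi(R):=\avg_R(1-v)=O(R^{-2}).
\]
Then $(M_0,g_0)$ is Euclidean space.
\end{lem}

\begin{proof}
By the Bishop--Gromov theorem it suffices to show that $A=A_{g_0}$ vanishes. This tensor is trace free and divergence free.

\emph{Step 1.} We compute with $v_j$ and $g_j$, omitting the index. Put
\[
q=\frac{|\n v|^2}{2v},\qquad\mathcal A=vA+\n^2v-qg\in\Gamma_k,\qquad S=\frac n{2v}(dv\otimes dv)^\circ .
\]
Let $\phi$ be the square of a cutoff function between $|z|=\frac43R$ and $|z|=\frac53R$. Since $\Delta v^2\ge2|\n v|^2$, the integral of $|\n v|^2$ over the support of $\n\phi$ is at most $CR^{n-2}(\psi(R)+o(1))$.

Integrate $\phi\,\s_2(vA+\n^2v)$ by parts, using $Ric=(n-2)A$. We get
\[
\int\phi\,\s_2(\mathcal A+qg)=\int\phi\big(\la vA,S\ra-\tfrac12v^2|A|^2\big)+O(\mathcal E),\qquad\mathcal E=R^{n-4}(\psi(R)+o(1)).
\]
Since $|S|^2=n(n-1)q^2$, this says that
\[
\int\phi\Big(\s_2(\mathcal A)+(n-1)q\,\s_1(\mathcal A)+\tfrac12|vA-S|^2\Big)\le C\mathcal E .
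\]
All three terms are nonnegative. Furthermore, since $|\mathcal A|\le\s_1(\mathcal A)$,
\[
\dv(q\n v)=-(n-2)q^2+O\big(q\,\s_1(\mathcal A)+q|vA-S|\big).
\]
Multiply by $\phi$ and integrate. It follows that
\[
\int\phi\,(q^2+v^2|A|^2)\le C\mathcal E .
\]
Let $j\to\infty$. If $\liminf R^{n-4}\psi(R)=0$, we conclude that $v\equiv1$ and $A=0$.

\emph{Step 2.} Suppose instead that $\psi(R)\ge cR^{4-n}$ for large $R$. Let $R_i$ maximize $\psi(R)R^{n-3}(1+R/i)^{4-n}$. Then $R_i\to\infty$, and
\[
\psi(\s R_i)\le\psi(R_i)\max(\s^{3-n},\s^{-1}).
\]
The subharmonic functions $(v(R_i\,\cdot)-1)/\psi(R_i)$ converge in $L^1_{\rm loc}(\R^n\setminus\{0\})$ to some $V\le0$ with $V\not\equiv0$.

The measure $vA+\n^2v$ takes values in $\overline\Gamma_k$, so it is bounded by its trace $\Delta v$. Consequently the rescalings of $A/\psi(R_i)$ converge, as distributions, to a trace-free and divergence-free tensor $B$ with $\n^2V+B\in\overline\Gamma_k$.

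The $O(n)$-average of $B$ is a multiple of $\n^2\rho^{2-n}$. On shells of radius $\s\to0$ we have $B=O(\s^{1-n})$ in the weak sense, so this multiple is zero. Thus the spherical mean of $V$ satisfies $\n^2\bar V\in\overline\Gamma_k$. By \eqref{radial}, $\bar V\le-c\rho^{-\tau}$ for large $\rho$. But the means of $V$ are $O(\rho^{-1})$, and $\tau<1$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
We may assume that $(M,g)$ is not conformal to the round sphere. Let $e^{-2w}g$ be the subcritical solutions given by (R4), with $\e\to0$. The maximum principle bounds $\min w$ from above. If $\min w$ is also bounded below, then (R1) and the Evans--Krylov theorem give a solution of \eqref{eq} in the limit, up to scaling.

So assume that $w(\xi)=\min w\to-\infty$. A constant multiple $\hat g$ of $e^{-2w}g$ satisfies
\begin{equation}\label{sub}
\s_k(\hat g)=2^{-k}\tbinom nk\,e^{2k\e(w-\min w)}\ge2^{-k}\tbinom nk .
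\end{equation}
By (R1) and (R2), near $\xi$ the metric $\hat g$ is close to a round metric $g_p$ of scale $\lambda\to0$.

\emph{Step 1: the background metric.} Since $R_g>0$, the conformal Laplacian has a positive Green function with pole $\xi$. It defines a scalar-flat metric $g_0$ on $M\setminus\{\xi\}$. In conformal normal coordinates \cite{LP}, and after normalization,
\[
|x|^4g_0=|dx|^2+h,\qquad h=h_2+h_3+O(|x|^4),
\]
with corresponding bounds for the derivatives. Here $h_d$ is a homogeneous polynomial of degree $d$ that is determined by $W(h_d)$. Put
\[
a^2=\lambda^4|h_2|^2+\lambda^6|h_3|^2+\lambda^8 .
\]
Let $g'$ be a conformal metric that equals $g_p(1+h)$ on a fixed ball about $\xi$. Outside a larger ball let it equal $4\lambda^2g_0$, and interpolate the conformal factors in between. The complement of the smaller ball has $g'$-diameter $O(\lambda)$. We call it the core, and we set $\varrho=\lambda$ there.

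\emph{Step 2: balancing.} We repeat the argument of Subsection \ref{highest} on $(M,g')$, with the core in place of $\infty$. Three points need comment.

First, $g_0$ is scalar-flat, so $|\mathcal V|\le C\lambda^2\varrho^{-3}$. If the elements of $\mathcal K$ are made constant on the core, their images under $\mathcal L$ obey the same bound. By conformal covariance, the Green function of the conformal Laplacian of $g'$ is comparable to $d_{g'}^{2-n}$, and it converges to that of the sphere. This gives \eqref{green}. Hence $|\varphi_1|\le C\lambda^2\varrho^{-1}$, and $\tilde\psi\to\psi$ uniformly.

Second, outside the core $|\n^jh|+|\n^j\varphi_1|\le Ca\varrho^{-4-j}$. We cut $Z_\xi$ off near the core. This changes the integral identities by $O(\lambda^{n-4})=o(a^3)$.

Third, $\mu\ge0$ still holds, by \eqref{sub}. On $\{\varrho\ge c\}$ the function $\mu$ contains an additional positive multiple of $\e(\log(1+|x|^2/\lambda^2)+o(1))$. In particular $\e\le C\mathfrak m$. The logarithm increases in $|x|$, while $\dv Z_\xi$ decreases and has mean zero. So their product has negative integral.

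Equation \eqref{bal} therefore becomes
\[
c\,Q_p(h,L_{Z_\xi}h)+m_\infty+c'\e=o(\mathfrak m),\qquad c,c'>0 ,
\]
and \eqref{weak} gives $\mathfrak m\le C(a^2+m_\infty+\e)$. For a round metric centered at $\xi$, the tensors $h_2$ and $h_3$ are $Q$-orthogonal by parity. Hence, by \eqref{QW},
\[
Q_p(h,L_{Z_\xi}h)=2Q_p(h_2,h_2)+3Q_p(h_3,h_3)+O(a\lambda^4)+o(a^2)\ge ca^2-C\lambda^8 .
\]
We conclude that $\mathfrak m\le C\lambda^8$.

\emph{Step 3: conclusion.} Write $\hat g=4\lambda^2v^{-2}g_0$. Since $u\ge1-o(1)$, the subharmonic functions $v$ converge in $L^1_{\rm loc}$ to some $v_\infty\le1$. On the end, the functions $v$ of \eqref{z} have the same limit.

Apply Lemma \ref{three} with a fixed large $R_1$ and with $R_2=\lambda^{8/n-1}$. By \eqref{green} and Step 2, $\avg_{R_2}|1-v|\le C\lambda^{16/n}$. Therefore
\[
R_1^\tau\avg'_{R_1}(1-v)\le C\lambda^{(8-N)/k}+CR_1^{\tau-2}.
\]
Since $N\le7$, the first term on the right tends to zero. So $\avg_R(1-v_\infty)=O(R^{-2})$.

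By Lemma \ref{rigid}, the limit of the metrics $g_0$ is Euclidean. Then $(M,g)$ is conformal to the round sphere, contrary to our assumption. This proves Theorem \ref{pos}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
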